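\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=25mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem{fact}{Fact}
\newtheorem{claim}{Claim}
\newtheorem{case}{Case}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}
\title{Acyclic edge coloring with $\Delta+\Delta^{6/7+o(1)}$ colors\\ and short dichromatic paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A proper edge coloring is acyclic if any two color classes together form a forest, and $\chi'_a(G)$ is the minimum number of colors in such a coloring of $G$. The Acyclic Edge Coloring Conjecture asserts that $\chi'_a(G)\le\Delta+2$, where $\Delta$ is the maximum degree. We prove that every graph satisfies $\chi'_a(G)\le\Delta+\Delta^{6/7+o(1)}$. More generally, for $r$ between $C\ln\Delta$ and $\Delta^{1/7-o(1)}$, we find a proper coloring with $\Delta+O(\Delta\ln\Delta/r)$ colors in which every dichromatic component is a path with fewer than $r$ edges. For every regular graph, this number of additional colors is optimal up to the logarithm.

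{\bf Keywords:} Acyclic edge coloring; Acyclic chromatic index; Dichromatic path; Semi-random method
\end{abstract}

\section{Introduction}

Graphs in this paper are finite and simple, and $\Delta$ stands for the maximum degree. A subgraph of an edge-colored graph is \emph{dichromatic} if it uses at most two colors. A proper edge coloring with no dichromatic cycle is \emph{acyclic}, and the \emph{acyclic chromatic index} $\chi'_a(G)$ is the minimum number of colors in such a coloring of $G$. The central problem on this parameter is due to Fiam\v{c}\'{\i}k \cite{F} and to Alon, Sudakov and Zaks \cite{ASZ}.

\begin{conjecture}\label{conj}
Every graph $G$ satisfies $\chi'_a(G)\le\Delta+2$.
\end{conjecture}

The first linear bound, $64\Delta$, is due to Alon, McDiarmid and Reed \cite{AMR}. The coefficient was lowered to $16$ in \cite{MR98}, to $9.62$ in \cite{NPS}, to $4$ in \cite{EP}, to $3.74$ in \cite{GKPT} and to $3.569$ in \cite{FLP}. Recently Kirousis, Livieratos and Singh \cite{KLS} reached $3.142$. (The bound $2\Delta-1$ was announced in the earlier preprint \cite{KL}.) Cai, Perarnau, Reed and Watts \cite{CPRW} obtained $(1+\varepsilon)\Delta$ when both $\Delta$ and the girth are large in terms of $\varepsilon$.

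For planar graphs additive bounds are known. Wang and Zhang \cite{WZ} proved $\Delta+6$, Shu and Lin \cite{SL} proved $\Delta+5$, and Cranston \cite{C} showed that $\Delta$ colors suffice when $\Delta$ is very large.

We do not settle Conjecture~\ref{conj}, but we prove it for all graphs up to an error term $\Delta^{6/7+o(1)}$.

\begin{theorem}\label{main}
There is a constant $C$ such that every graph $G$ with $\Delta\ge3$ satisfies
\[
\chi'_a(G)\le\Delta+C\Delta^{6/7}(\ln\Delta)^{C}.
\]
\end{theorem}

This follows from a stronger result, which also controls the dichromatic paths.

\begin{theorem}\label{paths}
There is a constant $C$ with the following property. Let $\Delta$ be sufficiently large, and let $r$ be an integer with $C\ln\Delta\le r\le\Delta^{1/7}(\ln\Delta)^{-C}$. Then every graph of maximum degree $\Delta$ has a proper edge coloring with at most $(1+C\ln\Delta/r)\Delta$ colors in which every component of the union of two color classes is a path with fewer than $r$ edges.
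\end{theorem}

In such a coloring two classes contain at most $(1-1/r)|V(G)|$ edges together. Hence every $\Delta$-regular graph needs more than $(1+1/r)\Delta$ colors, and Theorem~\ref{paths} is sharp up to the logarithm.

Our starting point is Kotzig's coloring of the complete graph on $\ZZ_p$, in which $xy$ has color $x+y$ \cite{Ko}. We give each vertex two random labels and let each color prescribe their sums along its edges. The second sum varies with the first label as a trigonometric polynomial, whose oscillation cancels around a short alternating cycle. What remains is a nonzero integer multiple of $\sqrt2$, so for most pairs of colors no short cycle can close.

The other pairs are confined to layered subgraphs. We color these one layer at a time, so that one end of each new edge still misses about half of the colors. For this we use the semi-random method with equalizing coins of Kahn \cite{Ka} and Molloy and Reed \cite{MRbook}, which was applied to acyclic colorings in \cite{CPRW}. Our treatment of cycles is related to the conflict-free matchings of \cite{DP,GJKKL}, where conflicts have bounded size. Finally, long paths are cut by a random recoloring, an idea from \cite{ASZ}.

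\section{Preliminary}

We write $\|x\|$ for the distance from a real number $x$ to the nearest integer. Besides Chernoff's bound, we need two standard tools; see \cite{MRbook}. Both concern a finite family of independent random variables.

\begin{fact}[Local Lemma]\label{LLL}
A family of bad events can be avoided simultaneously in each of the following situations.
\begin{itemize}
\item[(a)] Each event has probability at most $p$ and shares variables with at most $1/(4p)$ events, itself included.
\item[(b)] For some $\lambda\in(0,1/2]$ and every variable, $\sum\Pr(B)e^{2\lambda|B|}\le\lambda$. The sum is over the events $B$ depending on that variable, and $|B|$ is the number of variables of $B$.
\end{itemize}
\end{fact}

Part (b) is the general Local Lemma with $x_B=\Pr(B)e^{2\lambda|B|}$.

\begin{fact}[Talagrand]\label{Tal}
Let $X$ count objects, each of which, when present, has a \emph{certificate}: a set of at most $a$ variables whose values force its presence. Let $\mathcal E$ be an event of probability at most $1/4$. Suppose that outside $\mathcal E$ we have $X\le n$, and the certificates can be chosen so that each variable is in at most $b$ of them. Then
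\[
\Pr(|X-\operatorname{med}X|>t)\le6\exp(-t^2/(4abn))+\Pr(\mathcal E).
\]
\end{fact}

Indeed, for an outcome outside $\mathcal E$, weight each variable by the number of certificates containing it. The squares of the weights sum to at most $abn$, and lowering $X$ by $t$ requires changing variables of total weight at least $t$. Fact~\ref{Tal} now follows from the convex distance inequality \cite{T}.

\section{Structural lemmas}

\subsection{Coloring one layer}\label{layers}

Fix a constant $C_0$ and let $d$ be a sufficiently large integer. Put $g=\lceil\ln d\rceil$ and $k=g^2$. In the sequence
\[
k,\quad m,\quad \gamma^{-1},\quad \Lambda_0,\quad \Lambda,\quad Z,
\]
let each term be the $100$th power of the preceding one. Put
\[
T=g^2/\gamma,\qquad \theta=Z^2/\sqrt d,\qquad \varepsilon=Z^3/\sqrt d,\qquad \ell_0=\lceil(1+4\varepsilon)d\rceil .
\]

A \emph{layered system} is a graph of maximum degree at most $d^4$ with the following structure.
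\begin{itemize}
\item The vertices are partitioned into layers $V_0,V_1,\dots$. The edges are partitioned into a set $E_0$ inside $V_0$ and sets $E_i$ between $V_{i-1}$ and $V_i$.
\item Each edge $e$ has a list $Q(e)$ of $2\ell_0$ colors, and there are at most $d^4$ colors in all. A given color is in the lists of at most $d$ edges from a given vertex to a given layer.
\item Some pairs of distinct colors are \emph{partners}, and each color has at most $C_0d$ partners.
\end{itemize}
In this subsection, dichromatic paths and cycles are considered only for pairs of partners.

Step $i$ colors most of $E_i$ and \emph{discards} some vertices of $V_i$. In this step, let $B=V_i$, and let $A$ be the set of undiscarded vertices of $V_{i-1}$, with $A=\emptyset$ if $i=0$. Let $H$ be the set of edges of $E_i$ with both ends in $A\cup B$. Edges colored in earlier steps are \emph{old}. A \emph{$(c,b)$-link} is a maximal path of old edges colored $c$ or $b$ whose ends are two distinct vertices of $A$. A \emph{slot} is a pair $(x,c)$ of a vertex $x\in A\cup B$ and a color; it is an $A$-slot or a $B$-slot according to $x$.

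The system is \emph{ready} for step $i$ if the old coloring is proper, has no dichromatic cycle, and satisfies the following.
\begin{itemize}
\item[(R1)] Each $e\in H$ has a sublist $Q_0(e)\subseteq Q(e)$ of $\ell_0$ colors, none of them on an old edge adjacent to $e$. A color is in at most $(1-\varepsilon)\ell_0$ sublists at a vertex of $A$, and in at most $(1-\varepsilon)\ell_0/2$ sublists at a vertex of $B$.
\item[(R2)] Let $v_1,v_2\in A$ be distinct and let $c_1,c_2$ be colors. At most $\Lambda_0$ colors $b$ have this property: a $(c_1,b)$-link starts at $v_1$ with color $b$, and its other end is either $v_2$ or the other end of a $(c_2,b)$-link starting at $v_2$ with color $b$.
\end{itemize}
The system can be made ready for step $0$ by taking a random half of each list and applying Chernoff's bound and Fact~\ref{LLL}(a).

An edge is \emph{dropped} in step $i$ if it is in $H$ and is left uncolored, or if it is in $E_{i+1}$ and its end in $V_i$ is discarded. Distances are measured with links counted as additional edges.

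\begin{lemma}\label{layer}
Suppose that a layered system is ready for step $i$. There is a random procedure for step $i$ that colors edges from their lists and always leaves the system ready for step $i+1$. Each edge is dropped with probability $e^{-\Omega(g^2)}$. The procedure uses independent variables attached to vertices and edges, and whether an edge is dropped depends only on those within distance $O(kT)$ of it.
\end{lemma}

\begin{proof}
An \emph{option} is a pair $(e,c)$ with $e=uv\in H$ and $c\in Q_0(e)$. It uses three \emph{resources}: the edge $e$ and the slots $(u,c)$ and $(v,c)$. Any two of these determine the option.

A \emph{$(c,b)$-route} is a sequence of distinct vertices of $A\cup B$ joined by consecutive \emph{moves}. Each move is a $(c,b)$-link or an option of color $c$ or $b$, and the colors alternate at every inner vertex. Closed routes, on at least three vertices, are defined in the same way. Two links are never consecutive. A \emph{conflict} is a closed route with at most $k$ options. It has at least two options, and we also regard it as the set of its options.

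Give a route with $j$ options the \emph{weight} $(1.01/\ell_0)^j$. Of two successive options on a route, at least one is entered from $B$. Since $1.01^2/2<0.72^2$, condition (R1) gives the following estimate.
\begin{itemize}
\item[(W)] The $(c,b)$-routes with $j$ options and a given first vertex have total weight $O(0.72^j)$. If $j\ge1$ and the last vertex is also given, the total weight is $O(0.72^j/\ell_0)$.
\end{itemize}
For the second statement, note that there are at most two choices for the last option.

\medskip\noindent\emph{The parameters.}
Let $K$ be a large constant, depending only on $C_0$. For $t\le T$ define
\begin{gather*}
y_0=1-\varepsilon,\qquad y_{t+1}=(1-\gamma)y_t+\theta,\qquad
\sigma_t=y_t+\varepsilon-t\theta,\qquad \tau_t=(1+\sigma_t)/2,\\
\rho_t=(1-\gamma)^t,\qquad h_t=K\gamma\rho_t+3\gamma^{3/2},\qquad
q_t=(1-\gamma)\frac{\sigma_{t+1}\tau_{t+1}}{\sigma_t\tau_t}(1-h_t),\qquad
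\pi_t=\prod_{j<t}q_j,\\
\ell_{t+1}=\Big\lfloor\frac{q_t\ell_t}{1-\gamma}-Z\sqrt{\ell_t}\Big\rfloor,\qquad
p_t=(1+\sqrt\gamma)\frac{\gamma}{\ell_t}.
\end{gather*}
Then $\sigma_{t+1}=\sigma_t-\gamma y_t$ and $\tau_{t+1}=\tau_t-\gamma y_t/2$. As $T\theta=o(\varepsilon)$, we have $\rho_t/2\le y_t\le\sigma_t$, $\sigma_t\ge\varepsilon/2$ and $\sigma_T=(1+o(1))\varepsilon$. Also $\sum h_t=O(1)$ and $TZ=o(\sqrt{\varepsilon d})$. Induction therefore gives
\begin{equation}\label{sizes}
\ell_t=(1-o(1))\frac{\ell_0\pi_t}{\rho_t}=\Theta(\sigma_td),\qquad
p_t\pi_t=(1+o(1))\frac{\gamma\rho_t}{\ell_0},\qquad
p_t\rho_t=O(\gamma/\ell_0).
\end{equation}

\medskip\noindent\emph{The procedure.}
There are rounds $t=0,\dots,T-1$. At time $t$, before round $t$, we have a set $C_t$ of \emph{chosen} options, some \emph{open} resources, and some \emph{live} options, which use only open resources. Initially nothing is chosen, all resources are open and all options are live.

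For a live option $o$, consider the conflicts containing $o$ whose other options are all chosen or live. Give such a conflict the \emph{value} $p_t^j$, where $j$ is the number of its live options other than $o$. The procedure will ensure that $j\ge1$. Let $Y_1(o)$ and $Y_2(o)$ be the total values of those with $j=1$ and with $j\ge2$. Let $\NN(o)$ be the set of the other live options in those with $j=1$. We require the following.
\begin{itemize}
\item[(I1)] An open edge has exactly $\ell_t$ live options. An $A$-slot has at most $y_t\ell_t/\sigma_t$, and a $B$-slot has at most $y_t\ell_t/(2\tau_t)$.
\item[(I2)] Every live $o$ satisfies $Y_1(o)\le K\gamma\rho_t+\gamma^{3/2}$ and $Y_2(o)\le\gamma^{3/2}$.
\item[(I3)] At most $\Lambda^2$ options of $\NN(o)$ use any given resource. If live options $o,o'$ share no resource, then $|\NN(o)\cap\NN(o')|\le\Lambda^2$.
\end{itemize}
These conditions are enforced by \emph{cleaning} before each round. First, close every open edge that has fewer than $\ell_t$ live options or has a live option in a slot violating (I1). Reduce the live options of each remaining open edge to $\ell_t$ by a fixed rule. Second, close the edge of every option $o$ violating (I2) or (I3). An edge closed in this way stays uncolored, and its options cease to be live.

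Round $t$ consists of the following operations. All coins are independent, with probabilities determined by the state at time $t$.
\begin{enumerate}
\item \emph{Activate} each live option with probability $p_t$. Let $X_t$ be the union of $C_t$ and the activated options.
\item Choose an activated option if it shares no resource with another activated option, lies in no conflict contained in $X_t$, and passes a coin. The coin makes the probability of being chosen exactly $\gamma/\ell_t$.
\item Close the resources of the chosen options. Each slot may also be closed by a coin. The coin makes the total closing probability exactly $\gamma y_t/\sigma_t$ for an open $A$-slot and $\gamma y_t/(2\tau_t)$ for an open $B$-slot.
\item A live option $o$ stays live if its resources stay open, no conflict containing $o$ is contained in $X_t\cup\{o\}$, and it passes a further coin. The coin makes the probability of staying live exactly $q_t$.
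\end{enumerate}
Such coins exist. By (I1) and (I2), an activated option violates one of the first two conditions in operation 2 with probability $O(\gamma)$. For operation 3 use (I1). In operation 4, let $\kappa$ be the sum of the three closing probabilities. The first two conditions hold with probability at least $1-\kappa-Y_1(o)-Y_2(o)$, while $q_t\le1-\kappa-h_t+O(\gamma^2)$.

An open edge is colored in a round with probability exactly $\gamma$. Chosen options never share a resource and never contain a conflict.

\begin{claim}\label{product}
Let $C,P$ be sets of options and $E$ a set of edges, with at most $m^2$ members altogether, no two of which share a resource. The probability that, at time $t$ before cleaning, $C$ is chosen, $P$ is live and $E$ is open is at most
\[
2\big((1+o(1))/\ell_0\big)^{|C|}\pi_t^{|P|}\rho_t^{|E|}.
\]
Moreover, if $W$ consists of at most $m^2$ options on distinct edges, then
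\begin{equation}\label{spread}
\Pr(W\subseteq X_t)\le2(1.01/\ell_0)^{|W|}.
\end{equation}
\end{claim}

\begin{proof}
Fix the rounds in which the members of $C$ are to be chosen. Consider first a round in which none of them is to be chosen. Each remaining member must survive, and it does so with probability $q_j$ if it is an option and $1-\gamma$ if it is an edge, where $j$ is the number of the round.

An option $o$ can die for three reasons: one of its own coins; the activation of an option that shares a resource with $o$ or belongs to $\NN(o)$; or a conflict counted in $Y_2(o)$. An edge can die only through the activation of one of its options. By (I3), two members have $O(\Lambda^2)$ single activations in common. So both die with probability $O(\gamma^2+\gamma^{3/2}+p_j\Lambda^2)=O(\gamma^{3/2})$. By Bonferroni's inequality, the probability that all survive exceeds the product of the individual probabilities by a factor of at most $1+O(m^4\gamma^{3/2})$.

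In each of the at most $m^2$ other rounds, use only the probability of the required activations. Ignoring the survival of the other members costs a factor $1+O(m^2\gamma)$. The product of all the error factors is $1+o(1)$, and cleaning only removes live options and open edges. Now sum over the rounds, using $\sum_jp_j\pi_j\le(1+o(1))/\ell_0$.

For \eqref{spread}, split $W$ in all ways into a part in $C_t$ and a part activated in round $t$. The first part must use distinct resources, and the edges of the second must be open. Apply the first statement and $p_t\rho_t=O(\gamma/\ell_0)$.
\end{proof}

Call a probability \emph{negligible} if it is $e^{-\Omega(m)}$. Each of the remaining claims holds, for fixed arguments, except with negligible probability. There are only $e^{O(kg)}$ choices of arguments within distance $O(k)$ of a given vertex, so we may use a claim for all of these at once. Since $C_0=\emptyset$ and $C_{t+1}\subseteq X_t$, bounds on routes in the sets $X_t$ also apply to routes whose options are chosen.

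\begin{claim}\label{few}
A given resource has at most $m$ activated options. In the graph formed by the $(c,b)$-links and the options of $X_t$ colored $c$ or $b$, the component of a given vertex has at most $m$ activated options. It has at most $2m+2$ slots of these colors that have live options at time $t$.
\end{claim}

\begin{proof}
Condition on the state at time $t$. The expected number of activations at a resource is at most $2\gamma$, which gives the first statement. The links and chosen options form components of maximum degree two, each having at most two slots with live options. Thus the expected number of connected sets of $m$ activated options attached to a given one of these components is $O(\gamma)^m$. Finally, $m$ activated options join at most $m+1$ of these components.
\end{proof}

The next claims use a common counting argument. We select $m$ configurations in turn, each on $O(k)$ vertices. We keep a set $U$ of at most $m^2$ vertices, consisting of some roots and the vertices used so far. Suppose that a bad event guarantees at least $\nu$ choices at each turn, that the selected options lie on distinct edges, and that all conceivable choices at a turn have total weight at most $\nu/2$. By \eqref{spread} and Markov's inequality, the event then has probability at most $2\cdot2^{-m}$.

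\begin{claim}\label{bunch}
Let $x\ne y$ be vertices and $c$ a color. For at most $\Lambda$ colors $b$ there is a $(c,b)$-route from $x$ to $y$ that starts with color $b$ and has at most $k$ options, all in $X_t$. If $x\in B$, the bound is $\sqrt{\Lambda_0}$.
\end{claim}

\begin{proof}
Use the roots $x,y$. For each such $b$, follow its route until it first returns to $U$. By Claim~\ref{few}, this initial part is a single option for at most $m^3$ colors. By (R2), it is a single link for at most $m^2\Lambda_0$ colors, and for none if $x\in B$. So if the stated bound fails, at least half of the colors give a part with two or more moves. Such a part contains an option, and each of its options has an end outside $U$. By (W), the conceivable parts have total weight $O(C_0d\,m^2/\ell_0)=O(m^2)$. The counting argument applies.
\end{proof}

\begin{claim}\label{meet}
Let $x_1\ne x_2$ be vertices and $c_1,c_2$ colors. Call $b$ a meeting color if there are $(c_i,b)$-routes from $x_i$, for $i=1,2$, with the same last vertex, each of which is trivial or starts with color $b$ and has at most $k$ options, all in $C_t$. There are at most $m^3\Lambda$ meeting colors, and at most $\Lambda_0$ if $x_1,x_2\in B$.
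\end{claim}

\begin{proof}
Use the roots $x_1,x_2$. By Claim~\ref{bunch}, one of the routes returns to $U$ for at most $2m^2\Lambda$ colors, or $2m^2\sqrt{\Lambda_0}$ colors if both roots are in $B$. For every other color, stop both routes at the first vertex of the first route that lies on the second. They are now both single links for at most $\Lambda_0$ colors by (R2), and for none if the roots are in $B$. In the remaining pairs, one route contains an option and has its last vertex prescribed by the other. By (W), these pairs have total weight $O(C_0d/\ell_0)=O(1)$, and the counting argument applies.
\end{proof}

\begin{claim}\label{codegree}
Let $z$ be a resource, $a$ a live option, and $X\in\{C_t,X_t\}$. At most $\Lambda^2$ live options $o\ne a$ using $z$ lie with $a$ in a conflict contained in $X\cup\{o,a\}$. Moreover, {\rm(I3)} holds for given $o,o'$ after the first part of the cleaning.
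\end{claim}

\begin{proof}
Let $a$ have color $b$. Deleting $o$ and $a$ from the conflict leaves two routes joining the ends of $a$ to those of $o$.

Suppose that $z$ is an edge and $o$ has color $c\ne b$. One of the two routes is nontrivial and starts at an end of $a$ with color $c$. By Claim~\ref{bunch} there are at most $4\Lambda$ such colors $c$. At most one further option has color $b$.

Suppose that $z=(x,c)$. If $c\ne b$, the colors of the conflict are known. If $c=b$, Claim~\ref{bunch} leaves at most $2\Lambda$ choices for its second color. Once the colors are known, Claim~\ref{few} leaves at most $4m+4$ choices for the other slot of $o$. This proves the first statement, and with it the first half of (I3).

Now let $o_i=(u_iv_i,c_i)$, for $i=1,2$, share no resource, where $u_i\in B$. Let $a\in\NN(o_1)\cap\NN(o_2)$. The option $a$ is determined by $o_i$ and the second color of their conflict, by following links and chosen options from the ends of $o_i$.

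Suppose that the color of $a$ is neither $c_1$ nor $c_2$. As $u_1v_1\ne u_2v_2$, some end of $a$ is reached from distinct ends of $o_1$ and $o_2$. Claim~\ref{meet} bounds the number of these $a$ by $4m^3\Lambda$. If $c_1\ne c_2$, there are at most two other options $a$.

It remains to treat the case where $o_1,o_2,a$ have the same color. Let $b_1,b_2$ be the second colors of the two conflicts. Use the four roots $u_i,v_i$. By Claim~\ref{bunch}, for all but $4m^2\Lambda$ options $a$, none of the four routes from the roots to $a$ returns to $U$. For such an $a$, record the two routes from $u_1$ and $v_1$, which determine $a$. Record also the routes from $u_2$ and $v_2$ up to their first vertices on the former two. The recorded options lie on distinct edges, each with an end outside $U$.

Summed over $b_1$, the first two routes have weight $O(d)$. Summed over $b_2$, the part from $v_2$ has weight $O(k\Lambda_0)$, by (W) and (R2). The part from $u_2$ contains an option, so it has weight $O(k/\ell_0)$ for each $b_2$. The total is $O(k^2\Lambda_0)$. The counting argument bounds the number of these $a$ by $m^3\Lambda$, and (I3) follows.
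\end{proof}

\begin{claim}\label{hazard}
After the first part of the cleaning, {\rm(I2)} holds for a given option $o=(uv,c)$.
\end{claim}

\begin{proof}
Give a route whose options are chosen or live the value $p_t^j$, where $j$ counts its live options. A slot offers either at most one forced move, or live options of total value at most $2\gamma$. Fix the two ends, the two colors and the first color of a route. At most one such route has $j=0$. Those with $j\ge1$ have total value $O(p_t)$, because there are at most two choices for the last live option.

In particular, each second color contributes $O(p_t)$ to $Y_1(o)+Y_2(o)$. A conflict through a vertex $x\notin\{u,v\}$ splits into $o$ and two routes ending at $x$. By Claim~\ref{bunch}, for all but $2\Lambda$ second colors both routes must contain live options. So the conflicts through $x$ have total value
\[
O(\Lambda p_t+dp_t^2)=O(Z^{-6}).
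\]

Let $i\in\{1,2\}$ and suppose that $Y_i(o)>\gamma^{3/2}$. Consider sequences of $m$ conflicts counted in $Y_i(o)$ that have distinct second colors and pairwise share only the vertices $u,v$. By the preceding bounds, the products of their values sum to at least $(Y_i(o)/2)^m$.

Apart from $o$, the options in such a sequence share no resource. By Claim~\ref{product} and \eqref{sizes}, in the expectation of this sum a chosen option contributes at most $1.01/\ell_0$, and a live one at most $2\gamma\rho_t/\ell_0$. By (W), the expectation is at most $2\omega_i^m$, where
\[
\omega_1=O\Big(\gamma\rho_t\sum_jj\,0.72^j\Big)=O(\gamma\rho_t),\qquad
\omega_2=O\Big(\gamma^2\sum_jj^2\,0.73^j\Big)=O(\gamma^2).
\]
These constants depend on $C_0$ but not on $K$. For large $K$, Markov's inequality proves the claim.
\end{proof}

\begin{claim}\label{conc}
Let an open resource $z$ have $n_z$ live options and closing probability $\kappa_z$ in round $t$. If $z$ stays open, it retains
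\[
\frac{q_tn_z}{1-\kappa_z}\pm\tfrac12Z\sqrt{n_z}
\]
live options. In a given set of at most $2\ell_0$ $B$-slots, the number of open slots is multiplied by $\tau_{t+1}/\tau_t$, up to an additive error $Z\sqrt d$.
\end{claim}

\begin{proof}
By Markov's inequality, we may condition on a state at time $t$ for which Claims~\ref{few}, \ref{bunch} and \ref{codegree} fail nearby with negligible conditional probability. Let $\mathcal E$ be the event that they fail.

For a resource $w$, let $N_w$ count its activated options, and let $N'_w$ count those that are not chosen. Let $I_w$ indicate that no coin closes $w$. For a live option $o$, let $I_o$ indicate that it passes the coin in operation 4, and let $D_o$ indicate that it lies in a conflict contained in $X_t\cup\{o\}$. Put
\[
S=\sum_oI_o(1-D_o)\prod_wI_w(1-N_w+N'_w),
\]
where $o$ runs over the live options using $z$, and $w$ over the other two resources of $o$. If $z$ stays open, it retains exactly $S$ options.

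Expanding writes $S$ as a signed sum of $18$ variables. Each counts objects consisting of an option $o$ and at most two activated options at its other resources. Each object has a certificate of size $O(k)$. Outside $\mathcal E$, there are at most $m^2$ objects for each $o$, and an activated option $a$ has the following properties.
\begin{itemize}
\item It uses a resource other than $z$ of at most three of the options $o$.
\item It helps to certify $D_o=1$ for at most $\Lambda^2$ options $o$, by Claim~\ref{codegree}.
\item It helps to certify that another activated option is not chosen for at most $3m+\Lambda m$ such options. Indeed, the conflicts in $X_t$ through $a$ have at most $\Lambda$ second colors by Claim~\ref{bunch}, and Claim~\ref{few} applies to each.
\end{itemize}
Thus every variable, coins included, is in at most $\Lambda^3$ certificates. By Fact~\ref{Tal}, $S$ is within $\Lambda^2\sqrt{n_z}$ of a fixed number, except with negligible probability. Since $0\le S\le n_z$ and
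\[
\mathbb E(S\mid z\text{ stays open})=q_tn_z/(1-\kappa_z),
\]
the first statement follows. The second follows in the same way from the sum of $I_w(1-N_w+N'_w)$ over the open slots of the set.
\end{proof}

\medskip\noindent\emph{The effect of cleaning.}
By Claim~\ref{conc}, an edge that stays open retains at least $\ell_{t+1}$ options. An $A$-slot and a $B$-slot retain at most
\[
\frac{(1-\gamma)y_t\ell_{t+1}}{\sigma_{t+1}}+O(Z\sqrt d)
\qquad\text{and}\qquad
\frac{(1-\gamma)y_t\ell_{t+1}}{2\tau_{t+1}}+O(Z\sigma_t\sqrt d)
\]
options, respectively; here we use $y_t\le\sigma_t$ and \eqref{sizes}. The term $\theta$ in $y_{t+1}$ adds $\Theta(Z^2\sqrt d)$ and $\Theta(Z^2\sigma_t\sqrt d)$ to the corresponding bounds in (I1), and so absorbs the errors. Together with Claims~\ref{codegree} and \ref{hazard}, this shows that a given edge is closed by cleaning with negligible probability.

\medskip\noindent\emph{The end of the step.}
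Color the edges according to $C_T$. Then uncolor every option lying on a route with exactly $k$ options, all chosen. An edge is still open at time $T$ with probability at most $\rho_T\le e^{-g^2}$. By (W) and \eqref{spread}, it is uncolored at the end with probability at most $d^{O(1)}0.72^k$.

A dichromatic cycle would contain a new edge, and hence would be a closed route. It would be a conflict or contain a route with $k$ options. So no such cycle exists.

For $e\in E_{i+1}$ with end $u\in B$, consider the colors $c\in Q(e)$ for which $(u,c)$ is still open. We have $\tau_T=\frac12+(\frac12+o(1))\varepsilon$ and $TZ\sqrt d=o(\varepsilon d)$. By Claim~\ref{conc}, except with negligible probability, there are at least
\[
2\ell_0\tau_T-o(\varepsilon d)\ge\ell_0
\]
such colors, and we take $\ell_0$ of them as $Q_0(e)$. In the same way, a given color occurs in these sublists at a given $w\in V_{i+1}$ at most
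\[
d\tau_T+o(\varepsilon d)\le(1-\varepsilon)\ell_0/2
\]
times. At a vertex of $B$ it occurs at most $d\le(1-\varepsilon)\ell_0$ times.

Discard $u$ if the first estimate fails for an edge at $u$, if the second fails at a neighbor of $u$, or if the bound $\Lambda_0$ in Claim~\ref{meet} fails for $C_T$ with $x_1=u$. This has negligible probability. Now (R1) holds for step $i+1$. So does (R2), because each link of the next step is a route with fewer than $k$ options, all chosen.

Every operation, including the computation of the coin probabilities, inspects only the state within distance $O(k)$. This gives the last assertion of the lemma.
\end{proof}

\subsection{Labels that exclude most short cycles}\label{labels}

Let $G$ have sufficiently large maximum degree $\Delta$. For large constants $C_1$ and $C_2$, put
\[
L=\lfloor\Delta^{1/7}(\ln\Delta)^{-C_1}\rfloor .
\]
Choose primes $N\in[L,2L]$ and $s\in[C_2L^2,2C_2L^2]$, and put
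\[
n=2Ns\lceil\ln\Delta\rceil,\qquad d_0=\frac{\Delta}{2ns},\qquad d=\lceil d_0+\sqrt{d_0}\ln\Delta\rceil .
\]
Let $\varepsilon$ and $\ell_0$ be defined from $d$ as above. Since $d=\Theta(\Delta/(L^5\ln\Delta))$, we have $2\Delta\le d^4$, and $\varepsilon\le1/L$ if $C_1$ is large.

Give each vertex $v$ a label $(x(v),z(v))\in\ZZ_{2n}\times\ZZ_s$ so that no vertex has more than $d$ neighbors with the same label. Such labels exist by a uniformly random choice, Chernoff's bound and Fact~\ref{LLL}(a).

For $\alpha\in\{0,\dots,n-1\}$, let $\Gamma_\alpha$ be the graph on $\ZZ_{2n}$ in which $x$ and $x'$ are adjacent if $x+x'\in\{2\alpha,2\alpha+1\}$. It is the path
\[
\alpha,\ \alpha+1,\ \alpha-1,\ \alpha+2,\ \alpha-2,\ \dots,\ \alpha+n
\]
with a loop at each end. An edge $uv$ of $G$ has \emph{band} $\alpha$ if $x(u)x(v)$ is an edge of $\Gamma_\alpha$.

Delete from $\Gamma_\alpha$ all $x$ with $x\equiv-\alpha\pmod N$. The remaining components are the \emph{stretches} of $\alpha$, and each has fewer than $2N$ vertices. An edge of band $\alpha$ is a \emph{boundary edge} if the label $x$ of one of its ends was deleted. Otherwise both labels belong to one stretch, and we say that the edge lies in that stretch.

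Let $\alpha<n/2$. Reduction modulo $n$ maps both $\Gamma_\alpha$ and $\Gamma_{\alpha+n/2}$ two-to-one onto the same path on $\ZZ_n$, again with a loop at each end. As $N$ divides $n/2$, the deleted vertices correspond to each other. Consider a component of the reduced path after the deletion. Its preimage is $J\cup(J+n)$ for a stretch $J$ of $\alpha$, possibly with $J=J+n$, and likewise for $\alpha+n/2$. The edges of these two bands that lie in these stretches form a \emph{region}.

The regions partition the non-boundary edges, and different regions with the same bands are vertex-disjoint. The value of $x$ modulo $n$ divides a region into fewer than $2N$ layers. We number them along the path, starting at the loop if there is one.

Each band $\alpha$ gets its own set of $\lceil2(1+\varepsilon)\ell_0s\rceil$ \emph{main colors}. Their total number is
\begin{equation}\label{count}
(1+O(\varepsilon))\,2nsd=\Delta+O(\Delta/L).
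\end{equation}
For a color $c$ of band $\alpha$ and reals $\mu_c,\nu_c$ to be chosen, define on $\ZZ_{2n}$ the function
\[
f_c(x)=\sqrt2\,\frac{\alpha}{n}+\mu_c\cos\frac{\pi(x-\alpha)}{n}+\nu_c\cos\frac{2\pi(x-\alpha)}{n}.
\]
Fix a point $x_J$ in each stretch $J$ of $\alpha$, and put $F_c(J)=\lfloor sf_c(x_J)\rfloor\bmod s$. The function $f_c$ depends only on the cyclic distance from $x$ to $\alpha$, which varies by at most $N$ on a stretch. Hence, if $|\mu_c|,|\nu_c|\le4\ln\Delta$, then
\begin{equation}\label{approx}
F_c(J)/s\equiv f_c(x)+O(1/s)\pmod1\qquad\text{for all }x\in J,
\end{equation}
with an absolute implied constant.

Fix a region and a color $c$ of one of its bands, whose stretches in the region are $J$ and $J+n$. Put $S_c=F_c(J)+F_c(J+n)$. Two colors $c,c'$ of the same band are \emph{partners} in this region if $F_c$ and $F_{c'}$ agree on $J$ or on $J+n$. Colors $c,c'$ of its two different bands are partners if $S_c=S_{c'}$.

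\begin{lemma}\label{coeff}
For an absolute constant $C_0$, the numbers $\mu_c,\nu_c\in[-4\ln\Delta,4\ln\Delta]$ can be chosen so that
\begin{itemize}
\item[(a)] for each stretch $J$ of a band and each $\zeta\in\ZZ_s$, at least $2\ell_0$ colors $c$ of that band have $F_c(J)=\zeta$;
\item[(b)] in each region, every color has at most $C_0d$ partners.
\end{itemize}
\end{lemma}

\begin{proof}
Put $W=2\ln\Delta$. Choose the numbers independently, each as the sum of a uniform variable on $[-W,W]$ and an independent normal variable of mean $0$ and variance $\ln\Delta$. With probability $1-o(1)$ they all lie in $[-2W,2W]$.

Since $\cos^2\omega+\cos^22\omega\ge7/16$, the normal part of $f_c(x)$ has variance at least $\frac7{16}\ln\Delta$. So the $j$th Fourier coefficient of the distribution of $f_c(x)$ modulo $1$ has absolute value at most $\Delta^{-8j^2}$. Therefore
\[
\Pr(F_c(J)=\zeta)=(1+O(\Delta^{-8}))/s.
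\]
Chernoff's bound and a union bound give (a), and also (b) for partners in the same band.

Now let $c,c'$ have the bands $\alpha$ and $\alpha+n/2$ of a region. Fix $x\in J$ and put $\beta=\cos(2\pi(x-\alpha)/n)$. By \eqref{approx}, if the coefficients lie in $[-2W,2W]$, then $S_c=S_{c'}$ implies
\[
\|\sqrt2-2\beta(\nu_c+\nu_{c'})\|=O(1/s).
\]
This is impossible if $W|\beta|\le1/100$. Otherwise $2\beta\nu_{c'}$ has bounded density modulo $1$, so for fixed $\nu_c$ the displayed event has probability $O(1/s)$. Another application of Chernoff's bound completes (b).
\end{proof}

For an edge $e=uv$ of band $\alpha$ lying in a stretch $J$, let $Q(e)$ consist of $2\ell_0$ colors $c$ of band $\alpha$ with
\[
F_c(J)=z(u)+z(v).
\]
Given $u$, a color in $Q(uv)$ and the layer of $v$, the label of $v$ is determined. Hence \emph{every region is a layered system}.

\begin{lemma}\label{safe}
Let $v_0v_1\dots v_{2j}$, with $v_{2j}=v_0$, be a cycle of non-boundary edges, where $j\le L$. Suppose that $c\in Q(v_{2i}v_{2i+1})$ and $c'\in Q(v_{2i+1}v_{2i+2})$ for all $i$. Then the cycle lies in one region, and $c,c'$ are equal or are partners in that region.
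\end{lemma}

\begin{proof}
Let $\alpha,\alpha'$ be the bands of $c,c'$. Let $J_i$ and $J'_i$ be the stretches in which $v_{2i}v_{2i+1}$ and $v_{2i+1}v_{2i+2}$ lie. Summing $z$ over the cycle in two ways gives
\begin{equation}\label{balance}
\sum_{i<j}F_c(J_i)\equiv\sum_{i<j}F_{c'}(J'_i)\pmod s .
\end{equation}
Put $\delta=(\alpha'-\alpha)/n\in(-1,1)$ and $\xi_i=x(v_{2i})/(2n)\in\mathbb R/\ZZ$. Then $\xi_{i+1}=\xi_i+\delta+\eta_i$ with $|\eta_i|\le1/(2n)$. Consequently
\begin{equation}\label{wind}
w:=j\delta+\eta\ \text{ is an integer, where }\ \eta=\sum_{i<j}\eta_i\ \text{ and }\ |\eta|\le\frac{j}{2n}.
\end{equation}

\begin{case}
$\delta=0$.
\end{case}
All the edges lie in one stretch $J$. By \eqref{balance}, $jF_c(J)\equiv jF_{c'}(J)$. As $s$ is a prime greater than $j$, we get $F_c(J)=F_{c'}(J)$.

\begin{case}
$\delta=\pm1/2$.
\end{case}
The cycle lies in one region, and $j$ is even by \eqref{wind}. If $x,x'$ are adjacent in $\Gamma_{\alpha'}$, then $x,x'+n$ are adjacent in $\Gamma_\alpha$. Hence $J_{i+1}=J_i+n$, and similarly $J'_{i+1}=J'_i+n$. Now \eqref{balance} reads $(j/2)S_c\equiv(j/2)S_{c'}$, so $c$ and $c'$ are partners.

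\begin{case}
$2\delta$ is not an integer.
\end{case}
We derive a contradiction. Let $h\in\{1,2\}$. Since $n$ is even, $\|h\delta\|\ge h/n$, and so $|h\eta|\le j\|h\delta\|/2$. By \eqref{wind}, one of the numbers $\pm j\|h\delta\|+h\eta$ is an integer, and it cannot be zero. It follows that $\|h\delta\|\ge2/(3j)$.

Put $\Sigma_h=\sum_{i<j}\exp(2\pi\sqrt{-1}\,h\xi_i)$. Shifting the index by one gives
\[
\Sigma_h=\exp(2\pi\sqrt{-1}\,h\delta)\,\Sigma_h+O(j/n).
\]
Therefore $|\Sigma_h|=O(j^2/n)$. So the cosine terms of $f_c$ and $f_{c'}$, summed over the points $x(v_{2i})$, contribute $O(j^2\ln\Delta/n)=O(L/s)$.

Each edge of the cycle has exactly one end of the form $v_{2i}$. Apply \eqref{approx} at that end. Then \eqref{balance} gives $\|\sqrt2\,j\delta\|=O(L/s)$, and \eqref{wind} gives
\[
\|\sqrt2\,w\|=O(L/s)=O\big(1/(C_2L)\big).
\]
On the other hand, $1/n\le|\delta|\le1-1/n$ implies $1\le|w|\le L$. Since $|2w^2-a^2|\ge1$ for every integer $a$, we have $\|\sqrt2\,w\|\ge1/(4L)$. This is a contradiction when $C_2$ is large.
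\end{proof}

\subsection{Cutting long paths}

\begin{lemma}\label{cut}
Let $\Delta$ be large and let $r$ be an integer with $6\ln\Delta\le r\le\sqrt\Delta$. Suppose that $G$ has a proper edge coloring with no dichromatic cycle of length at most $r$. Then some edges can be recolored with $O(\Delta\ln\Delta/r)$ new colors so that the coloring is acyclic and has no dichromatic path with $r$ edges.
\end{lemma}

\begin{proof}
Let $p=6\ln\Delta/r$ and $\kappa=\lceil Dp\Delta\rceil$, where $D$ is a large constant. Independently recolor each edge with probability $p$, using a uniformly random one of $\kappa$ new colors. We list the bad events. For each type we bound the total probability of the events that depend on a given edge.
\begin{itemize}
\item Two adjacent edges get the same new color: $2\Delta p^2/\kappa\le2p/D$.
\item No edge of an originally dichromatic path with $r$ edges is recolored: $2\Delta re^{-pr}$.
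\item Some $j\ge2$ edges, joined into a cycle by $j$ edges of one original color, get the same new color: $\Delta^{j-1}\kappa(p/\kappa)^j\le pD^{1-j}$.
\item Some $j=\lfloor r/2\rfloor$ edges, joined into a path by $j-1$ edges of one original color, get the same new color: $O(j\Delta pD^{1-j})$.
\item A cycle with $2j$ edges gets two new colors alternately: $p^2D^{2-2j}$.
\item A path with $r$ edges gets two new colors alternately: $O(r\Delta p^2D^{2-r})$.
\end{itemize}
Apply Fact~\ref{LLL}(b) with $\lambda=p/4$. The second type contributes $2\Delta re^{-pr/2}=2r\Delta^{-2}=o(p)$. The other types contribute $O(p/D)+o(p)$, since $e^{2\lambda}<2$ and $r\ge6\ln\Delta$. So all bad events can be avoided.

An originally dichromatic cycle has more than $r$ edges, and so it contains a recolored edge. The resulting coloring therefore has the required properties.
\end{proof}

\section{The main result}

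\begin{proof}[Proof of Theorem~\ref{paths}]
Use the labels, regions and lists of Section~\ref{labels}. We construct a proper edge coloring with $\Delta+O(\Delta/L)$ colors and no dichromatic cycle of length at most $2L$. For large $C$ we have $6\ln\Delta\le r\le L$, so Lemma~\ref{cut} then finishes the proof.

\medskip\noindent\emph{Coloring the regions.}
Carry out the steps of Section~\ref{layers} in all regions in parallel. There are at most $2N$ steps. Put $M=\lceil kT\ln^2\Delta\rceil$. We claim that each step can be performed with the following property.
\begin{itemize}
\item[($\ast$)] For every vertex $v$, at most $M$ regions drop in this step an edge with an end within distance two of $v$ in $G$.
\end{itemize}
Fix the outcome of the earlier steps, and apply Lemma~\ref{layer} independently in all regions. For a given $v$, the expected number of regions counted in ($\ast$) is $O(\Delta^3)e^{-\Omega(g^2)}<1/2$. By independence, ($\ast$) fails at $v$ with probability at most $2^{-M}$.

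The graph formed by $G$ and the current links of all regions has maximum degree $\Delta^{O(1)}$. So each failure event shares variables with $\Delta^{O(kT)}$ others, and Fact~\ref{LLL}(a) proves the claim.

Regions that share main colors are vertex-disjoint. Hence the partial coloring obtained is proper.

\medskip\noindent\emph{Coloring the dropped edges.}
Let $D$ be a large integer constant. In each region, assign to every dropped edge $e$ a uniformly random pair in $Q(e)\times\{1,\dots,D\}$. There are $\kappa=2\ell_0D$ choices for each edge. We forbid
\begin{itemize}
\item adjacent edges with the same pair;
\item cycles alternating between a pair $(c,a)$ and a main color $c'$;
\item cycles alternating between pairs $(c,a)$ and $(c',a')$,
\end{itemize}
where in the last two types $c'$ equals $c$ or is a partner of $c$. A color is in at most $2d$ lists at a vertex. So for a given edge, and cycles of length $2j\ge4$, the total probabilities of the three types are at most
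\[
\frac{4d}{\kappa},\qquad
\frac{(C_0d+1)(2d)^{j-2}}{\kappa^{j-1}},\qquad
\frac{D(C_0d+1)(2d)^{2j-2}}{\kappa^{2j-1}}.
\]
For large $D$, Fact~\ref{LLL}(b) with $\lambda=1/2$ gives an assignment avoiding all of them.

To share these colors between regions, we use a cover-free family \cite{EFF}. There are at most $\Delta$ regions. Put $M'=\lceil10M^2\ln\Delta\rceil$. Assign to each region $R$ a set $P_R\subseteq\{1,\dots,M'\}$ so that no set is contained in the union of $M$ others. Random sets of density $1/M$ have this property, except with probability at most $\Delta^{M+1}e^{-M'/(4M)}<1$.

Let $e$ be an edge of $R$ that was dropped in step $i$ and has the pair $(c,a)$. Consider the other regions $R'$ that drop in step $i$ an edge adjacent to $e$ or joined to $e$ by an edge. By ($\ast$), some $b\in P_R$ belongs to none of their sets $P_{R'}$. Give $e$ the \emph{extra color} $(i,b,a,\bar c)$, where $\bar c$ is the position of $c$ among the $O(ds)$ main colors of the two bands of $R$. The number of extra colors is
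\[
O(NM'ds)=O(\Delta NM'/n)=o(\Delta/L).
\]

If two edges with the same extra color are adjacent or joined by an edge, then they lie in the same region and have the same pair. Thus the coloring is still proper. Moreover, on a dichromatic cycle, the edges of each color come from a single main color, which belongs to all their lists.

Suppose that such a cycle has length at most $2L$. By Lemma~\ref{safe}, it lies in one region, and the two main colors are equal or are partners. This is excluded by Lemma~\ref{layer} if no extra color occurs on the cycle, and by the choice of the pairs otherwise.

\medskip\noindent\emph{Coloring the boundary edges.}
If $uv$ has band $\alpha$ and $x(u)\equiv-\alpha\pmod N$, then
\[
3x(u)+x(v)\equiv0\text{ or }1\pmod N .
\]
A vertex has at most $2\Delta/N$ neighbors with a given value of $x$ modulo $N$. So the boundary edges form a graph of maximum degree at most $\Delta_1=8\Delta/N$.

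Fix a boundary edge $e$ and an integer $j\ge2$. We count the cycles through $e$ in which $j$ boundary edges alternate with $j$ edges of one color already used. For a given color there are at most $\Delta_1^{j-2}$ of them.

Suppose that the color is a main color of band $\beta$. A boundary edge followed by an edge of band $\beta$ changes the residue $y$ of $x$ modulo $N$ by one of eight maps
\[
y\longmapsto3^{\pm1}y+2\beta+\text{constant},
\]
where the constant does not depend on $\beta$. Start at a fixed end of $e$. For each of the $8^j$ sequences of maps, closing the cycle is a linear equation for $2\beta$ modulo $N$. Its coefficient, multiplied by $3^j$, is a positive integer of size at most $j9^j\le18^j$.

If $18^j<N$, then at most $8^j$ residues $\beta$ are possible. If $18^j\ge N$, there are at most $18^j$ residues altogether. Each residue accounts for at most $\Delta_1$ main colors, and there are at most $\Delta_1$ extra colors. Hence the number of cycles is at most $19^j\Delta_1^{j-1}$.

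Color the boundary edges independently and uniformly with $\lceil D\Delta_1\rceil$ further colors. Forbid adjacent edges of the same color, cycles as above whose boundary edges all get one color, and dichromatic cycles of boundary edges. For a given edge, and cycles of length $2j$, the total probabilities are at most $2/D$, $19^jD^{1-j}$ and $D^{2-2j}$. For large $D$, Fact~\ref{LLL}(b) with $\lambda=1/2$ applies once more.

All edges are now properly colored, and there is no dichromatic cycle of length at most $2L$. By \eqref{count}, the number of colors is $\Delta+O(\Delta/L)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For large $\Delta$, apply Theorem~\ref{paths} with the largest admissible $r$. For bounded $\Delta$, use $\chi'_a(G)\le64\Delta$ from \cite{AMR}. The theorem follows on increasing $C$.
\end{proof}

\end{document}
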